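\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\nvol}{\widehat{\mathrm{vol}}}
\begin{document}
\begin{center}
{\bf Symplectic forms on normal singularities: equivalence and normal forms}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the symplectic forms on an arbitrary normal complex analytic germ by a cohomology class, and we determine exactly when the Darboux theorem holds. We deduce that two normal affine varieties with good $\C^*$-actions and symplectic forms of nonzero weights are isomorphic as symplectic varieties once their germs at the vertices are isomorphic. The actions and the weights may differ, and the singularities are arbitrary. In weight zero uniqueness always fails. In the second half we prove that every complex analytic symplectic singularity, not assumed algebraic, is equivalent to a unique conical one. Moreover it is determined, together with its symplectic form, by a finite infinitesimal neighbourhood of the point.
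\end{abstract}

\begin{center}
{\bf Introduction}
\end{center}

Let $(X,0)$ be a normal complex analytic germ of dimension $2n>0$, with local ring $(O,\m)$. A {\em symplectic form} on $(X,0)$ is the germ at $0$ of a closed nondegenerate holomorphic 2-form on $X_{reg}$. Two germs with symplectic forms are {\em equivalent} if some biholomorphism carries one form to the other. We say that {\em the Darboux theorem holds} on $(X,0)$ if all symplectic forms on it are equivalent.

Namikawa [Na 1] raised the equivalence problem for such germs and solved a graded version of it. A $\C^*$-action on a normal affine variety $X=\mathrm{Spec}\,R$ is {\em good} if $R=\oplus_{i\ge0}R_i$ with $R_0=\C$. If $\omega$ is an algebraic symplectic form of weight $l$ on $X_{reg}$, we call $(X,\omega)$ a {\em homogeneous pair}. By [Na 1, Theorem (3.1)], when $l\ne0$ any two symplectic forms of weight $l$ differ by a $\C^*$-equivariant automorphism. One counterexample with $l=0$ is given there.

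Later work concerns {\em symplectic singularities} [Be], that is, the case where $X$ has canonical singularities. A homogeneous pair with canonical singularities is called a {\em conical symplectic variety}; it has $l>0$ by [Na 1, Lemma (2.2)]. Kaledin conjectured that every symplectic singularity is conical. After the work of Namikawa and Odaka [N-O], this was proved for germs of algebraic varieties by Xu and Zhuang [X-Z 3], and Odaka [Od] added a hyperk\"ahler cone metric. Xu and Zhuang also proved the Darboux theorem for symplectic singularities, and showed that formally isomorphic conical symplectic varieties are algebraically isomorphic.

We go beyond these results in two ways. We solve the equivalence problem with no hypothesis on the singularities. For symplectic singularities we remove the hypothesis of algebraicity and prove finite determinacy.

Let $\Omega^{[p]}$ be the $O$-module of germs at $0$ of holomorphic $p$-forms on $X_{reg}$, and let $Z^2\subset\Omega^{[2]}$ be the space of closed forms. Let $\Theta$ be the module of vector fields on $(X,0)$, and $\Theta^0$ the submodule of those vanishing at $0$. Put
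$$\Omega_+:=\{\alpha\in\Omega^{[1]};\ \alpha(\Theta^0)\subset\m\},\qquad H:=Z^2/d\Omega^{[1]},\qquad H_+:=Z^2/d\Omega_+ .$$
We call a symplectic form {\em tame} if every vector field has the same value at $0$ as some Hamiltonian vector field. This is automatic if $\Theta=\Theta^0$, for example at an isolated singular point. Our main result is:

{\bf Theorem (1.1)}. {\em Let $(X,0)$ be any normal germ which has a symplectic form.

(i) Two symplectic forms are equivalent if and only if their classes in $H_+$ lie in the same orbit of $\Aut(X,0)$.

(ii) $\Aut(X,0)$ acts on $H$ through a finite group $\Gamma$. Two tame symplectic forms are equivalent if and only if their classes in $H/\Gamma$ agree.

(iii) The Darboux theorem holds on $(X,0)$ if and only if $H=0$ and every symplectic form is tame.}

For homogeneous pairs this gives a sharper form of Namikawa's theorem which covers all weights.

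{\bf Theorem (2.1)}. {\em Let $(X,\omega)$ and $(X',\omega')$ be homogeneous pairs of weights $l$ and $l'$.

(i) Suppose $l,l'\ne0$. If $X\cong X'$ as varieties, or merely $(X,0)\cong(X',0)$ as analytic germs, then there is an algebraic isomorphism $\phi:X\to X'$ with $\phi^*\omega'=\omega$, under which the two actions commute. If $X=X'$ as $\C^*$-varieties and $l=l'$, one can take $\phi$ equivariant.

(ii) If $l\ne0$, every symplectic form $\sigma$ on the germ $(X,0)$ is equivalent to $\omega+\sigma_0$, where $\sigma_0$ is the weight zero part of $\sigma$.

(iii) If $l=0$, then $\lambda\omega$ is equivalent to $\omega$ on $(X,0)$ for only finitely many $\lambda\in\C^*$.}

{\bf Example 1}. For a singular homogeneous pair of dimension two, $H\cong R_{-l}$ (Remark (2.3)). The surface $x^2+y^3+z^7=0$, with weights $(21,14,6)$, has $l=-1$ and $R_1=0$. So the Darboux theorem holds on it, although it is not even log canonical. The cone over a smooth plane curve of degree $e\ge4$ and genus $g$ has $l=3-e$. Its homogeneous symplectic form is unique up to equivalence, but the equivalence classes of all its symplectic forms make up $\C^g/\Gamma$.

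In the second half of the article we prove:

{\bf Theorem (4.1)}. {\em Let $(X,0)$ be a complex analytic germ with canonical singularities and a symplectic form $\omega$.

(i) $(X,0,\omega)$ is equivalent to the germ at the vertex of a conical symplectic variety $(W,\omega_W)$. The pair $(W,\omega_W)$ is unique up to algebraic isomorphism.

(ii) There is an integer $N$ with the following property. If $(X',0,\omega')$ is any normal germ of the same dimension with a symplectic form, and $O_{X',0}/\m_{X',0}^N\cong O/\m^N$ as $\C$-algebras, then $(X',0,\omega')$ is equivalent to $(X,0,\omega)$.}

In particular every analytic symplectic singularity is algebraic. In (ii), $X'$ is not assumed canonical, and the given isomorphism need not respect the forms.

{\bf Example 2} (cf. Remark (4.3)). For the Du Val singularity $xy=z^k$ one can take $N=k+1$, and no smaller number. For the nilpotent cone of a simple Lie algebra with Coxeter number $h$ one can take $N=h+1$. In rank at least two this cone is not finitely determined as a complex space, since a general perturbation of high order has an isolated singularity.

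Section 1 develops Moser's method [Mo] on a normal germ; compare Pym [Py, \S3.2] for log symplectic forms on manifolds. Section 2 treats homogeneous pairs. In Section 3 we carry the stable degeneration theorem over to Gorenstein canonical analytic germs, by combining algebraic approximation with a boundedness theorem. In Section 4 we deduce Theorem (4.1), following the strategy of [N-O] and [X-Z 3]. Section 5 states two questions that we have not settled.
\vspace{0.2cm}

{\bf 1. Symplectic forms on a normal germ}

This section proves Theorem (1.1). The modules $\Theta$ and $\Omega^{[p]}$ are finitely generated, and $\Omega_+$ contains $dO$ and $\m\Omega^{[1]}$. Put $V:=\Theta/\Theta^0\subset T_0X$.

Let $\omega$ be a symplectic form. By normality $\xi\mapsto i_\xi\omega$ is an isomorphism $\Theta\to\Omega^{[1]}$. We write $\beta\mapsto\beta^\sharp$ for its inverse, so that
\begin{equation}\label{skew}
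\beta^\sharp(f)=-\beta((df)^\sharp)\qquad(f\in O).
\end{equation}
The numbers $(df)^\sharp(g)(0)$ define a skew form on $\m/\m^2$. The values at $0$ of the Hamiltonian fields $(df)^\sharp$ make up the annihilator of its radical. Hence $\omega$ is tame if and only if
\begin{equation}\label{tame}
u(f)(0)=0\quad\mbox{whenever } u\in\Theta \mbox{ and } (df)^\sharp\in\Theta^0 .
\end{equation}

{\bf Proposition (1.2)}. {\em Let $\omega_0,\omega_1$ be symplectic forms with $\omega_1-\omega_0=d\alpha$, $\alpha\in\Omega^{[1]}$. Assume that (a) $\alpha\in\Omega_+$, or (b) both forms are tame. Then they are equivalent. If a compact group $K$ acts on $(X,0)$ and multiplies both forms by the same character, the equivalence can be chosen $K$-equivariant.}

{\em Proof}. Put $\omega_s=\omega_0+s\,d\alpha$. Then $\omega_s^n=f_s\omega_0^n$ with $f_s\in O[s]$, and $\omega_s$ is symplectic exactly when $f_s(0)\ne0$. This defines a connected open set $B\subset\C$ containing $0$ and $1$. Write $\beta^\sharp_s$ for the operation $\sharp$ of $\omega_s$; it depends holomorphically on $s\in B$. We look, locally on $B$, for a holomorphic family $h_s\in O$ such that
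$$v_s:=(\alpha-dh_s)^\sharp_s\in\Theta^0 .$$

In case (a), $\xi\mapsto\alpha(\xi)(0)$ is a linear form on $V\subset T_0X$. So there is $h\in O$ with $(\alpha-dh)(\Theta)\subset\m$. By (\ref{skew}) we can take $h_s=h$.

In case (b), embed $(X,0)$ in $(\C^m,0)$ and consider the map $h\mapsto(dh)^\sharp_s(0)$ from linear functions to $V$. It is holomorphic in $s$ and surjective for $s=0,1$. Remove from $B$ the closed discrete set where it is not surjective. Then $B$ is still connected, and locally on $B$ we can solve $(dh_s)^\sharp_s(0)=\alpha^\sharp_s(0)$ holomorphically.

In both cases $L_{v_s}\omega_s=d\alpha=\partial\omega_s/\partial s$. This equation and the condition $v_s\in\Theta^0$ survive averaging over $K$, so we may assume $v_s$ invariant. The vector field $\partial/\partial s-v_s$ on $X\times B$ is tangent to $\{0\}\times B$. Its local flow gives equivariant automorphisms $\phi_s$ of $(X,0)$ with $\phi_s^*\omega_s=\omega_{s_0}$, for $s$ near any given $s_0\in B$. The connectedness of $B$ finishes the proof. Q.E.D.

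Shrink $X$ and let $\pi:Y\to X$ be the functorial log resolution [Wl]. It is an isomorphism over $X_{reg}$, and its exceptional divisor $E=\sum E_i$ supports a $\pi$-ample divisor. Put $F=\pi^{-1}(0)$. The arguments in the next lemma go back to [S-S]; see also [G-K].

{\bf Lemma (1.3)}. {\em Let $\gamma\in\Omega^{[1]}$. If $\gamma$ is closed, then $\pi^*\gamma$ is holomorphic on $Y$. If $\pi^*\gamma$ is holomorphic, then $\gamma\in\Omega_+$.}

{\em Proof}. We use the negativity lemma: if an exceptional real divisor $D$ has a positive coefficient, then some component with positive coefficient is covered by compact curves $C$ with $D\cdot C<0$. See [BCHM, Lemma 3.6.2]; the reduction to surfaces by hyperplane sections works equally over a germ.

The form $\pi^*\gamma$ is meromorphic. Let $D\ge0$ be the smallest divisor such that it is a section of $\Omega^1_Y(\log E)(D)$. Suppose $D\ne0$, and let $E_1$ be a component given by the negativity lemma, with coefficient $k>0$. The residue along $E_1$ is a section of $O_{E_1}(D)$, hence zero. At a general point of $E_1=\{z=0\}$ write
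$$\pi^*\gamma=z^{-k}(a\,dz/z+b),$$
where $b$ does not involve $dz$. Let $a_0,b_0$ be the restrictions of $a,b$ to $z=0$. Closedness gives $da_0+kb_0=0$. As $a_0=0$, we get $b_0=0$, against the minimality of $D$.

Thus $\pi^*\gamma$ is a closed logarithmic form, with constant residues $c_i$. The residue sequence gives $\sum c_i\,c_1(E_i)=0$ in $H^1(Y,\Omega^1_Y)$. So $\sum c_iE_i$ has degree zero on every compact curve. The negativity lemma, applied to its real and imaginary parts and their negatives, shows that all $c_i$ vanish.

For the second claim let $\xi\in\Theta^0$. By functoriality it lifts to a vector field $\tilde\xi$ on $Y$. The flow of $\tilde\xi$ preserves $F$ and each $E_i$, hence an ample line bundle on the projective set $F$. By Borel's fixed point theorem $\tilde\xi$ has a zero $y\in F$. Then $\gamma(\xi)(0)=(\pi^*\gamma)(\tilde\xi)(y)=0$. Q.E.D.

{\bf Lemma (1.4)}. {\em $\Aut(X,0)$ has a subgroup $\Aut^0$ of finite index, each element of which is joined to the identity by a family $\phi_t\in\Aut(X,0)$ that is holomorphic in $t$ near $[0,1]$.}

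{\em Proof}. The group $\Aut(\hat O)=\varprojlim\Aut(O/\m^k)$ is pro-algebraic, with Lie algebra $\hat\Theta^0=\Theta^0\otimes\hat O$. So its image $G$ in $GL(\m/\m^2)$ is an algebraic group, whose Lie algebra is the image of $\Theta^0$. Let $\Aut^0$ consist of the automorphisms whose linear part lies in the identity component of $G$.

Take $\phi\in\Aut^0$. We are free to compose $\phi$ with flows of elements of $\Theta^0$. So we may assume that its linear part is the identity. Then $\phi^*=\exp\eta$ with $\eta\in\hat\Theta^0$ and $\eta(\m)\subset\m^2\hat O$. Approximate $\eta$ by a convergent field and compose again. This makes $\phi$ tangent to the identity to as high an order as we wish. By the Artin--Rees lemma we may thus assume $\eta\in\m\hat\Theta^0$.

We now use a construction from the theory of singular foliations (cf. [A-S]). Let $\xi_1,\dots,\xi_r$ generate $\Theta^0$, and put
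$$\Phi(x,s)=\exp(s_1\xi_1)\circ\cdots\circ\exp(s_r\xi_r)(x),\qquad\tilde\Phi(x,s)=(\Phi(x,s),s).$$
Then $\tilde\Phi$ is an automorphism of $(X\times\C^r,0)$, and $\tilde\Phi_*\partial_{s_j}=\partial_{s_j}+\eta_j$. Here $\eta_j$ is a vector field in the $X$-direction which vanishes on $\{0\}\times\C^r$ and equals $\xi_j$ at $s=0$. By flatness, the fields in the $X$-direction vanishing on $\{0\}\times\C^r$ form the module $\Theta^0\otimes_OO_{X\times\C^r,0}$. By Nakayama's lemma the $\eta_j$ generate it. Hence $\eta=\sum b_j\eta_j$ with $b_j\in\m\hat O[[s]]$.

The derivation $\tilde\eta=\sum\tilde\Phi^*(b_j)\partial_{s_j}$ of $\hat O[[s]]$ is $\hat O$-linear, raises the $\m$-adic order, and satisfies $\tilde\eta\circ\Phi^*=\Phi^*\circ\eta$. Therefore $\exp(\tilde\eta)\circ\Phi^*=\Phi^*\circ\phi^*$. Setting $s=0$, we find that the analytic equation
$$\Phi(x,s(x))=\phi(x)$$
has the formal solution $s_j(x)=\exp(\tilde\eta)(s_j)|_{s=0}\in\m\hat O$. By Artin's theorem [Ar 1] it has a convergent solution with $s_j\in\m$. The maps $\phi_t(x)=\Phi(x,ts(x))$ are tangent to the identity, so they are automorphisms. They join the identity to $\phi$. Q.E.D.

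{\bf Lemma (1.5)}. {\em If exact symplectic forms exist on $(X,0)$ and are all equivalent, then they are tame.}

{\em Proof}. The group $\Aut(X,0)$ acts on the finite dimensional space $Q=\Omega^{[1]}/\Omega_+$, and $\Theta^0$ acts on it by Lie derivatives. Let $\mathfrak l\subset\mathrm{End}(Q)$ be the image of $\Theta^0$, and let $L$ be the connected Lie subgroup of $GL(Q)$ with Lie algebra $\mathfrak l$. A family $\phi_t$ as in Lemma (1.4) satisfies $\frac{d}{dt}\phi_t^*=\phi_t^*L_{\xi_t}$ with $\xi_t\in\Theta^0$. So $\Aut^0$ acts through $L$.

Let $U\subset Q$ be the set of classes $[\alpha]$ with $d\alpha$ symplectic. It has interior points, as nondegeneracy is an open condition in a finite dimensional family. If $d\alpha'=\phi^*d\alpha$, then $[\alpha']=\phi^*[\alpha]$ by Lemma (1.3). So $U$ is covered by finitely many $L$-orbits, and one of those meeting $U$ has full dimension. In other words, there is a symplectic form $\omega=d\alpha$ with $\mathfrak l\cdot[\alpha]=Q$.

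Let $u\in\Theta$. Since $[L_\xi\alpha]=[i_\xi\omega]$, there is $\xi\in\Theta^0$ with $i_{u-\xi}\omega\in\Omega_+$. If $(df)^\sharp\in\Theta^0$, then (\ref{skew}) gives $u(f)(0)=(u-\xi)(f)(0)=0$. By (\ref{tame}), $\omega$ is tame, and so is every form equivalent to it. Q.E.D.

{\bf Proof of Theorem (1.1)}. Part (i) follows from Proposition (1.2)(a).

For $\beta\in Z^2$ and $\phi_t$ as in Lemma (1.4), with velocity field $\xi_t$, we have
$$\phi_1^*\beta-\beta=d\int_0^1\phi_t^*(i_{\xi_t}\beta)\,dt .$$
Hence $\Aut^0$ acts trivially on $H$. Together with Proposition (1.2)(b), this proves (ii) and the ``if'' part of (iii).

Suppose that $\beta\in Z^2$ has a nonzero class in $H$, and let $\omega$ be symplectic. The forms $\omega+s\beta$ are symplectic for all but finitely many $s$, and their classes are distinct. As $\Gamma$ is finite, they fall into uncountably many equivalence classes. So the Darboux theorem forces $H=0$, and then Lemma (1.5) gives tameness. Q.E.D.

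We record the case of canonical singularities, which we need for germs not known to be algebraic. Compare the Darboux theorem of [X-Z 3] and [Na 1, Remark (3.4)].

{\bf Corollary (1.6)}. {\em If $(X,0)$ has canonical singularities, then $H_+=0$ and the Darboux theorem holds.}

{\em Proof}. The singularities are rational, so every holomorphic form on $X_{reg}$ extends to $Y$ by [K-S]. Lemma (1.3) gives $\Omega_+=\Omega^{[1]}$.

Let $\beta\in Z^2$. As $R^2\pi_*O_Y=0$, every element of $(R^2\pi_*\mathbf Z)_0=H^2(F,\mathbf Z)$ is the Chern class of a line bundle. A numerically trivial line bundle on $F$ has torsion Chern class. So a class in $H^2(F,\C)$ which vanishes on all curves is zero. This applies to $[\pi^*\beta]$. Let $\mathcal Z^1$ be the sheaf of closed holomorphic 1-forms on $Y$. The obstruction to a holomorphic primitive of $\pi^*\beta$ lies in $(R^1\pi_*\mathcal Z^1)_0$, which injects into $(R^2\pi_*\C)_0$ because $R^1\pi_*O_Y=0$. Hence $\beta$ is exact. Q.E.D.

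{\bf Remark (1.7)}. Suppose that $S$ is a singular normal surface germ with free tangent sheaf. Then $X=T^*S\cong S\times\C^2$ carries the canonical exact symplectic form. All Hamiltonian fields vanish at $(0,0)$, while $V=\C^2$, so this form is not tame. By Lemma (1.5), $X$ has inequivalent exact symplectic forms. Thus for this $X$ one cannot replace $H_+$ by $H$ in Theorem (1.1)(i). Such a surface $S$ is announced in the preprint [OA]. Nothing else in this article depends on it.
\vspace{0.2cm}

{\bf 2. Homogeneous pairs}

Let $(X,\omega)$ be a homogeneous pair. Write $\rho_t$ for the action of $t\in\C^*$, and $\zeta$ for the vector field generating it. The following lemma replaces any hypothesis on the singularities in Theorem (2.1).

{\bf Lemma (2.2)}. {\em We have $\beta(\zeta)(0)=0$ for all $\beta\in\Omega^{[1]}$. Consequently $i_\zeta\sigma\in\Omega_+$ for all $\sigma\in\Omega^{[2]}$.}

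{\em Proof}. Averaging over $S^1$ does not change $c:=\beta(\zeta)(0)$. So we may assume that $\beta$ is invariant. It then extends to all of $X_{reg}$, and $\beta(\zeta)$ is the constant $c$.

Choose $e>0$ such that $\oplus_kR_{ke}$ is generated by $R_e$, and put $\bar X=X/\mu_e$. Then $\bar X-\{0\}$ is the $\C^*$-bundle of the dual of an ample line bundle on the normal variety $P=\mathrm{Proj}\,R$. The form $\beta$ descends to a holomorphic form on $\bar X_{reg}$; it suffices to check this in codimension one, where the quotient map is $z\mapsto z^k$ in one coordinate. If $c\ne0$, a multiple of it is a holomorphic connection on the bundle over $P_{reg}$. But $P_{reg}$ contains a smooth projective curve, and a line bundle with a holomorphic connection on such a curve has degree zero [At]. Hence $c=0$.

The last claim follows from $(i_\zeta\sigma)(\xi)=-(i_\xi\sigma)(\zeta)$. Q.E.D.

{\bf Proof of Theorem (2.1)}. Let $\sigma\in Z^2$. Cartan's formula gives
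$$\rho_{e^{i\theta}}^*\sigma-\sigma=d\,i_\zeta\Bigl(\sqrt{-1}\int_0^\theta\rho_{e^{i\tau}}^*\sigma\,d\tau\Bigr).$$
Averaging over $\theta$ and using Lemma (2.2), we get $\sigma-\sigma_0\in d\Omega_+$. In particular
\begin{equation}\label{zero}
\omega\in d\Omega_+\quad\mbox{if } l\ne0 .
\end{equation}

(ii) The function $(\omega+\sigma_0)^n/\omega^n$ is $1$ plus homogeneous terms of nonzero weight. So $\omega+\sigma_0$ is symplectic near $0$. It has the same class in $H_+$ as $\sigma$, and Theorem (1.1)(i) applies.

(iii) Suppose that $\omega=d\alpha$. By averaging we may take $\alpha$ invariant. Then $\alpha(\zeta)$ is constant and $i_\zeta\omega=L_\zeta\alpha-d(\alpha(\zeta))=0$, which is absurd. So $\omega$ has a nonzero class in $H$, and the claim follows from the finiteness of $\Gamma$.

(i) For the last sentence, use (\ref{zero}) and Proposition (1.2) with $K=S^1$. An $S^1$-equivariant automorphism of the germ preserves each $R_i$, so it is algebraic and $\C^*$-equivariant.

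Next we show that $X\cong X'$ implies $(X,0)\cong(X',0)$. Let $k(x)$ be the dimension of the space of values at $x$ of the vector fields on $X$. The fields of negative weight span the Lie algebra of a unipotent group $U$ acting on $X$. It is normalised by $\C^*$, and $k(0)=\dim U\cdot0$. If $x\notin U\cdot0$, the orbit of $x$ under $U\rtimes\C^*$ has $U\cdot0$ in its boundary, so $k(x)>k(0)$. Thus $U\cdot0$ is the locus where $k$ is minimal. The vertex of $X'$ also minimises $k$, so it corresponds to a point of $U\cdot 0$.

Now identify the two germs. The space $d\Omega_+$ does not depend on any action. By (\ref{zero}) and Proposition (1.2), we may choose the identification so that $\omega=\omega'$. We make it algebraic by conjugating tori, an idea also used in [X-Z 3, \S6].

Let $\mathcal G$ be the pro-algebraic group of pairs $(g,c)\in\Aut(\hat O)\times\C^*$ such that $g$ multiplies the Poisson bracket by $c$. The two actions give homomorphisms $\rho,\rho':\C^*\to\mathcal G$. Let $\mathcal G_k$ be the image of $\mathcal G$ in $\Aut(O/\m^k)\times\C^*$, for $k\ge2$. The maps $\mathcal G_{k+1}\to\mathcal G_k$ are surjective with unipotent kernels $U_k$. Choose successively maximal tori $T_k\subset\mathcal G_k$ containing the image of $\rho$, with $T_{k+1}$ mapping onto $T_k$.

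Some $g_2\in\mathcal G_2$ conjugates $\rho'$ into $T_2$. If $g_k$ conjugates $\rho'$ into $T_k$, a lift of it conjugates $\rho'$ into $U_k\rtimes T_{k+1}$. After multiplication by an element of $U_k$, this lift $g_{k+1}$ conjugates $\rho'$ into $T_{k+1}$. Using the limit of the $g_k$, we may assume that $\rho$ and $\rho'$ commute on $\hat O$ and that $\omega'$ is a constant multiple of $\omega$. Composing with some $\rho_t$, we make this constant $1$.

The ring $R$ is the sum of the eigenspaces of $\rho$ in $\hat O$. These are finite dimensional and $\rho'$-stable, so $R$ lies in the coordinate ring $R'$ of $X'$. By symmetry $R=R'$. Q.E.D.

{\bf Remark (2.3)}. Let $\dim X=2$. By the proof above, $H$ is spanned by the forms of weight zero, that is, by $R_{-l}\,\omega$. An invariant 1-form $\beta$ has $i_\zeta d\beta=0$, hence $d\beta=0$. So $H\cong R_{-l}$, as used in Example 1.
\vspace{0.2cm}

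{\bf 3. Degenerations of analytic germs}

Let $A=\C[y_1,\dots,y_m]/(g_1,\dots,g_r)$ be a domain, where $y_i$ has real weight $w_i>0$ and $g_j$ is homogeneous of weight $e_j$. Let $(O,\m)$ be a noetherian local $\C$-algebra with residue field $\C$ and $\dim O=\dim A$. Given generators $y_1,\dots,y_m$ of $\m$, let $F^b$ (resp. $F^{>b}$) be the ideal generated by the monomials of weight $\ge b$ (resp. $>b$). We say that $O$ {\em degenerates to} $A$, or to $\mathrm{Spec}\,A$, if for some such generators the surjection
$$\C[y]\to\mathrm{gr}_FO:=\oplus_bF^b/F^{>b}$$
induces $A\cong\mathrm{gr}_FO$. For example, suppose that $v$ is a valuation whose ideals define the $\m$-adic topology and that $\mathrm{gr}_vO=A$. Then any lifts of the $y_i$ will do, and $F$ is the filtration by $v$.

{\bf Lemma (3.1)}. {\em Suppose that $O$ degenerates to $A$.

(i) Let $N\ge2$ satisfy $N\min w_i>e_j$ for all $j$. If $O'$ is another such local ring of the same dimension and $O'/\m'^N\cong O/\m^N$, then $O'$ degenerates to $A$.

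(ii) $O$ also degenerates to $A$ for all nearby weights for which the $g_j$ remain homogeneous.}

{\em Proof}. We claim that degeneration is equivalent to the conditions $g_j(y)\in F^{>e_j}$. Indeed, these make $\mathrm{gr}_FO$ a quotient of the domain $A$. For a proper quotient, the length of $O/F^b$ would grow at most like $b^{\dim A-1}$. This is impossible because $F^b\subset\m^{\lfloor b/\max w_i\rfloor}$.

Now (i) follows from $\m^N\subset F^{>e_j}$. For (ii), write each $g_j(y)$ as an $O$-linear combination of finitely many monomials of weight $>e_j$. These finitely many inequalities persist. Q.E.D.

(3.2) {\em The associated family}. Suppose that $O$ is the local ring of a normal germ $(X,0)$, and that it degenerates to $X_0=\mathrm{Spec}\,A$ with integral weights. Then $O=\C\{y\}/(G_1,\dots,G_r)$, where $G_j$ is $g_j$ plus terms of higher weight. Put
$$\Psi(y,t)=(t^{w_1}y_1,\dots,t^{w_m}y_m).$$
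On the inverse image under $\Psi$ of a small ball, the equations $t^{-e_j}\Psi^*G_j=0$ define a space $\mathcal X$ which is flat over the $t$-line. Its central fibre is $X_0$, and $(\Psi,t)$ identifies $\mathcal X-X_0$ with $X\times\C^*$. The space $\mathcal X$ is normal, because $X_0$ is a reduced Cartier divisor with normal complement. The group $\C^*$ acts with weight $w_i$ on $y_i$ and $-1$ on $t$, leaving $\Psi$ invariant. A function $f\in O$ lies in $F^b$ exactly when $t^b$ divides $\Psi^*f$.

The next lemma is the analytic version of the degeneration given by a Koll\'ar component ([Xu], [L-X]).

{\bf Lemma (3.3)}. {\em The local ring of a Gorenstein canonical germ $(X,0)$ of dimension $\ge 2$ degenerates, with integral weights, to a Gorenstein canonical variety $X_0$.}

{\em Proof}. Shrink $X$ so that it is Stein and $K_X$ has a generator $\nu$. Take a projective log resolution $\pi:Y\to X$ with $\m O_Y=O_Y(-M)$, and an effective exceptional $\mathbf Q$-divisor $J$ with $-J$ relatively ample. Write $\mathrm{div}(\pi^*\nu)=\sum k_iE_i$ and $M+J=\sum m_iE_i$. If $J$ is small and general, the minimum $\lambda$ of the numbers $(k_i+1)/m_i$ is attained for a single index, say $i=1$, and $\pi(E_1)=\{0\}$.

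Choose a general effective $B\sim_{\mathbf Q}-\lambda(M+J)$ with small coefficients. Then $B+\lambda(M+J)=c\,\mathrm{div}(\pi^*g)$ for some $g\in\m$ and some rational $c>0$. The divisor
$$\Delta:=c\,\mathrm{div}(\pi^*g)-\mathrm{div}(\pi^*\nu)$$
has simple normal crossing support. Its coefficient along $E_1$ is $1$, and its other coefficients are $<1$. Put $v=\mathrm{ord}_{E_1}$; thus $c\,v(g)=k_1+1$.

Obtain $\Delta'$ from $\Delta$ by replacing the coefficient of $E_1$ by $1/2$ and the negative coefficients by $0$. Then $(Y,\Delta')$ is klt and $K_Y+\Delta'\sim_{\mathbf Q}-\frac12E_1+E'$, where $E'$ is effective, exceptional and does not contain $E_1$. The relative log canonical ring of a klt pair that is projective over a complex space is locally finitely generated [Fu]. In our case, a Veronese subring of it is a Veronese subring of the domain $\oplus_{b\ge0}\{f\in O;\ v(f)\ge b\}$. So this domain is finitely generated over $O$. Hence $O$ degenerates to $A=\mathrm{gr}_vO$. Let $\mathcal X$ be the family (3.2).

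The space $\mathcal X$ is open in a weighted blowing up of $X\times\C$. The divisor $X_0$ corresponds to the exceptional divisor of the blowing up of $Y\times\C$ along $E_1\times\{0\}$. So $t^{-k_1-1}\Psi^*\nu\wedge dt$ generates $K_{\mathcal X}$. Put $\tilde g=t^{-v(g)}\Psi^*g$ and $\mathcal D=c\,\mathrm{div}(\tilde g)$. The multivalued form $g^{-c}\nu\wedge dt/t$ has divisor $-X_0-\mathcal D$ on $\mathcal X$, and divisor $-\Delta\times\C-Y\times\{0\}$ on $Y\times\C$.

It follows that $(\mathcal X,X_0+\mathcal D)$ is log canonical. Moreover, every divisor of log discrepancy zero over it is monomial with respect to $E_1\times\C$ and $Y\times\{0\}$, say with weights $(p,q)$. The holomorphic function $\tilde g$ has order $(p-q)v(g)$ along such a divisor. This is positive unless $p=q$, that is, unless the divisor is $X_0$. Hence $(\mathcal X,X_0)$ is plt. By adjunction $X_0$ is normal and klt with $K_{X_0}\sim0$; see [K-M, 5.50, 5.51], whose proofs use only relative Kawamata--Viehweg vanishing and so apply to complex spaces. Thus $X_0$ is Gorenstein canonical. Q.E.D.

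(3.4) {\em Results on algebraic singularities}. Let $\nvol(Z)>0$ denote the normalized volume [Li] of an algebraic klt singularity $Z$. Let $W$ be a klt affine variety with a torus action, and let $\xi$ be a real cocharacter which grades its coordinate ring positively. Then $(W,\xi)$ is a {\em K-semistable cone} if the weight valuation of $\xi$ minimises the normalized volume at the vertex. We use the following theorems.

(a) ([X-Z 1] and the works cited there; see [X-Z 2, \S2].) On an algebraic klt singularity $Z$, the normalized volume has a minimiser $v$, unique up to scaling. The ring $\mathrm{gr}_vO_Z$ is finitely generated and defines a K-semistable cone $W$ with $\nvol(W)=\nvol(Z)$. As $v$ is quasi-monomial, Izumi's inequality shows that $O_Z$ degenerates to $W$ in our sense.

(b) ([B-L].) The function $\nvol$ is lower semicontinuous in $\mathbf Q$-Gorenstein flat families of klt singularities.

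(c) ([X-Z 2, Theorem 1.1].) The K-semistable cones of given dimension with $\nvol\ge\epsilon>0$ occur as fibres of finitely many $\mathbf Q$-Gorenstein flat families over bases of finite type. Each family has a fibrewise good action of a torus, of which $\xi$ is a real cocharacter.

(d) ([X-Z 3, Theorem 1.6(2)], applied to the weight valuation.) Let $W$ be a Gorenstein K-semistable cone, and let $a$ be the weight of a homogeneous generator of $K_W$. Then every nonzero homogeneous $p$-form on $W_{reg}$ has weight at least $pa/\dim W$.

{\bf Proposition (3.5)}. {\em The local ring of a Gorenstein canonical analytic germ $(X,0)$ of dimension $\ge2$ degenerates to a Gorenstein K-semistable cone.}

{\em Proof}. Take $X_0$ as in Lemma (3.3), and put $\epsilon=\nvol(X_0)$.

First we fix an order of approximation. We claim that there is $N\ge2$ such that every K-semistable cone of dimension $\dim X$ with $\nvol\ge\epsilon$ has a presentation with $N\min w_i>e_j$ for all $j$. Stratify the families in (c) so that each has a connected base and an equivariant presentation with fixed characters. Within one family the multigraded Hilbert function is constant, and so is the character of a pluricanonical generator. These data determine the normalized volume as a function of $\xi$. By the uniqueness in (a), at most one ray of vectors $\xi$ makes some fibre K-semistable. So only finitely many ratios $e_j/w_i$ occur, and the claim follows.

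Next we approximate $X$, using the notation of (3.2) for the degeneration to $X_0$. Choose finitely many homogeneous generators $(a_{kj})_j$ of the module of relations among the $g_j$. By flatness they lift to relations
$$\sum_jA_{kj}G_j=0,$$
where $A_{kj}$ is $a_{kj}$ plus terms of higher weight. Regard these as polynomial equations in the unknowns $A_{kj}$ and $G_j$. By [Ar 2] they have a solution $A'_{kj},G'_j$ in algebraic power series which agrees with the given one to arbitrarily high order. The $G_j'$ define an algebraic singularity $Z$ with
$$O_Z/\m_Z^N\cong O/\m^N .$$
All relations among the $g_j$ still lift to the $G'_j$. So $\dim Z=\dim X$, and $O_Z$ degenerates to $X_0$. The Rees construction gives a flat algebraic family over the line, with special fibre $X_0$ and other fibres $Z$. Hence $Z$ is Gorenstein with rational singularities [El], so canonical. By (b), $\nvol(Z)\ge\epsilon$.

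By (a), $O_Z$ degenerates to a K-semistable cone $W$ with $\nvol(W)\ge\epsilon$. By the choice of $N$ and Lemma (3.1)(i), $O$ degenerates to $W$ too.

Finally, make the weights integral by Lemma (3.1)(ii) and rescaling, and form the family (3.2) with central fibre $W$. The divisor of $\Psi^*\nu\wedge dt$ is a multiple of the principal divisor $W$. So $K_W\sim0$, and the klt variety $W$ is Gorenstein. Q.E.D.
\vspace{0.2cm}

{\bf 4. Normal forms and finite determinacy}

This section proves Theorem (4.1). Let $W$ be a Gorenstein canonical affine variety of dimension $2n$ with a good $\C^*$-action. Let $a$ be the weight of a homogeneous generator of $K_W$. We call $W$ {\em balanced} if every nonzero homogeneous 2-form on $W_{reg}$ has weight at least $a/n$.

The two steps in the next proof are those of [X-Z 3, \S3] and [N-O, \S3]. We give them in full because our germ is not assumed to be algebraic or canonical.

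{\bf Proposition (4.2)}. {\em Let $(X,0)$ be a normal germ with a symplectic form $\omega$. If $O$ degenerates to a balanced variety $W=\mathrm{Spec}\,A$, then $W$ has a symplectic form $\omega_W$ of weight $a/n$, and $(X,0)\cong(W,0)$.}

{\em Proof}. Form the family (3.2). Regard $\Psi^*\omega$ as a relative 2-form on the locus where $\mathcal X\to\C$ is smooth. It is meromorphic along $W$, since $f\omega$ comes from the ambient space for some nonzero $f\in O$. Let $l$ be its order along $W$. Then $\tilde\omega=t^{-l}\Psi^*\omega$ restricts to a nonzero closed 2-form $\omega_W$ on $W_{reg}$. This form is homogeneous of weight $l$, hence algebraic. Since $W$ is balanced, $nl\ge a$.

Let $a'$ be the order of $\Psi^*\omega^n$ along $W$; clearly $a'\ge nl$. The relative form $t^{-a'}\Psi^*\omega^n$ has neither zeros nor poles, so it restricts to a generator of $K_W$ of weight $a'$. Thus $a'=a$, and therefore $a=nl$. It follows that $\tilde\omega$ is nondegenerate on every fibre. In particular $(W,\omega_W)$ is a conical symplectic variety.

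By normality the Poisson bracket of $\tilde\omega$ extends to $\mathcal X$. This means that $\{F^b,F^c\}\subset F^{b+c-l}$ in $O$. So
$$\mathcal R=\oplus_{b\in\mathbf Z}F^bt^{-b},$$
with the bracket $t^l\{\;,\;\}$, is a graded Poisson $\C[t]$-algebra. Here $t$ has weight $-1$, and $\mathcal R/(t)=A$.

By [Na 2] (see also [Na 3]), a conical symplectic variety has a $\C^*$-equivariant universal Poisson deformation over an affine space whose coordinates have positive weights. So a graded Poisson deformation of $A$ over the dual numbers $\C[\varepsilon]$ is trivial if $\varepsilon$ has negative weight.

We construct compatible graded Poisson homomorphisms $s_k:A\to\mathcal R/(t^k)$, starting from $s_1=\mathrm{id}$. Given $s_k$, let $A'\subset\mathcal R/(t^{k+1})$ be the inverse image of $s_k(A)$. It is a graded Poisson deformation of $A$ over $\C[\varepsilon]$, where $\varepsilon=t^k$ has weight $-k$. Hence there is a Poisson section $s:A\to A'$. Let $s_{k+1}$ be the weight preserving component of $s$. The difference $s-s_{k+1}$ takes values in $\varepsilon A'$, and products and brackets of two elements of $\varepsilon A'$ vanish. Comparing weights, we see that $s_{k+1}$ is again a Poisson section.

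The part of weight $b$ of $\mathcal R/(t^k)$ is $F^b/F^{b+k}$. So in the limit the $s_k$ give a ring homomorphism $A\to\hat O$ which induces the identity on the associated graded rings. Hence $\hat O_{W,0}\cong\hat O$. By [Ar 1] the two germs are biholomorphic. Q.E.D.

{\bf Proof of Theorem (4.1)}. The germ is Gorenstein, since it is canonical and $\omega^n$ generates $K_X$. By Proposition (3.5), $O$ degenerates to a Gorenstein K-semistable cone $(W,\xi)$. Let $T$ be the torus generated by $\xi$, so that no nontrivial character of $T$ vanishes on $\xi$.

Let $\kappa$ be the character of a generator of $K_W$. Let $\chi_1,\dots,\chi_q$ be the characters of homogeneous generators of the module of 2-forms on $W_{reg}$. By (3.4)(d),
$$\langle n\chi_k-\kappa,\xi\rangle\ge0\qquad(1\le k\le q),$$
and equality forces $n\chi_k=\kappa$. So the same inequalities hold for every rational cocharacter $\xi'$ of $T$ close to $\xi$. An integral multiple of such a $\xi'$ makes $W$ balanced. By Lemma (3.1)(ii), $O$ still degenerates to $W$ for this grading.

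(i) Proposition (4.2) gives a conical symplectic variety $(W,\omega_W)$ and an isomorphism $(X,0)\cong(W,0)$. By Corollary (1.6) we can choose the isomorphism so that it matches the forms. Uniqueness is Theorem (2.1)(i).

(ii) Take $N$ as in Lemma (3.1)(i) for the balanced variety $W$. Then $O_{X',0}$ degenerates to $W$. Proposition (4.2) gives $(X',0)\cong(W,0)\cong(X,0)$, and Corollary (1.6) matches the forms. Q.E.D.

{\bf Remark (4.3)}. The proof shows that any $N\ge2$ with $N\min w_i>\max e_j$ works, for any balanced grading of $W$. The surface $xy=z^k$ with weights $(k,k,2)$ is balanced, which gives $N=k+1$. This is optimal, because $xy=z^k$ and $xy=z^{k+1}$ have the same algebra $O/\m^k$. The nilpotent cone with its scaling action is K-semistable by [X-Z 3, Theorem 1.4], hence balanced. Its equations have degree at most $h$, which gives $N=h+1$.
\vspace{0.2cm}

{\bf 5. Problems}

Example 1 shows that the term $\sigma_0$ in Theorem (2.1)(ii) cannot be dropped when $l<0$.

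{\bf Problem (5.1)}: {\em Is $H_+=0$ for every homogeneous pair with $l>0$?}

By Corollary (1.6), this would follow from a positive answer to [Na 1, Problem (7.1)], which asks whether $l>0$ forces canonical singularities. We have not settled either question.

{\bf Problem (5.2)}: {\em Is $H$ finite dimensional for every normal germ with a symplectic form?}

\begin{center}
{\bf References}
\end{center}

[A-S] Androulidakis, I., Skandalis, G.: The holonomy groupoid of a singular foliation, J. Reine Angew. Math. {\bf 626} (2009), 1-37

[Ar 1] Artin, M.: On the solutions of analytic equations, Invent. Math. {\bf 5} (1968), 277-291

[Ar 2] Artin, M.: Algebraic approximation of structures over complete local rings, Publ. Math. IHES {\bf 36} (1969), 23-58

[At] Atiyah, M.: Complex analytic connections in fibre bundles, Trans. Amer. Math. Soc. {\bf 85} (1957), 181-207

[Be] Beauville, A.: Symplectic singularities, Invent. Math. {\bf 139} (2000), 541-549

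[BCHM] Birkar, C., Cascini, P., Hacon, C., McKernan, J.: Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010), 405-468

[B-L] Blum, H., Liu, Y.: The normalized volume of a singularity is lower semicontinuous, J. Eur. Math. Soc. {\bf 23} (2021), 1225-1256

[El] Elkik, R.: Singularit\'es rationnelles et d\'eformations, Invent. Math. {\bf 47} (1978), 139-147

[Fu] Fujino, O.: Minimal model program for projective morphisms between complex analytic spaces, arXiv:2201.11315

[G-K] Graf, P., Kov\'acs, S.: An optimal extension theorem for 1-forms and the Lipman-Zariski conjecture, Doc. Math. {\bf 19} (2014), 815-830

[K-S] Kebekus, S., Schnell, C.: Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities, J. Amer. Math. Soc. {\bf 34} (2021), 315-368

[K-M] Koll\'ar, J., Mori, S.: Birational geometry of algebraic varieties, Cambridge University Press, 1998

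[Li] Li, C.: Minimizing normalized volumes of valuations, Math. Z. {\bf 289} (2018), 491-513

[L-X] Li, C., Xu, C.: Stability of valuations and Koll\'ar components, J. Eur. Math. Soc. {\bf 22} (2020), 2573-2627

[Mo] Moser, J.: On the volume elements on a manifold, Trans. Amer. Math. Soc. {\bf 120} (1965), 286-294

[Na 1] Namikawa, Y.: Equivalence of symplectic singularities, arXiv:1102.0865

[Na 2] Namikawa, Y.: Poisson deformations of affine symplectic varieties, Duke Math. J. {\bf 156} (2011), 51-85

[Na 3] Namikawa, Y.: Notes on Poisson deformations of symplectic varieties, arXiv:2601.01131

[N-O] Namikawa, Y., Odaka, Y.: Canonical torus action on symplectic singularities, arXiv:2503.15791

[Od] Odaka, Y.: Symplectic singularity as hyperK\"ahler cone, arXiv:2610.35510

[OA] OpenAI: A singular normal affine surface with free tangent sheaf, preprint, September 2026, github.com/openai/math

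[Py] Pym, B.: Elliptic singularities on log symplectic manifolds and Feigin--Odesskii Poisson brackets, arXiv:1507.05668

[S-S] van Straten, D., Steenbrink, J.: Extendability of holomorphic differential forms near isolated hypersurface singularities, Abh. Math. Sem. Univ. Hamburg {\bf 55} (1985), 97-110

[Wl] W{\l}odarczyk, J.: Resolution of singularities of analytic spaces, Proceedings of G\"okova Geometry-Topology Conference 2008, 31-63

[Xu] Xu, C.: Finiteness of algebraic fundamental groups, Compositio Math. {\bf 150} (2014), 409-414

[X-Z 1] Xu, C., Zhuang, Z.: Stable degenerations of singularities, J. Amer. Math. Soc. {\bf 38} (2025), 585-626

[X-Z 2] Xu, C., Zhuang, Z.: Boundedness of log Fano cone singularities and discreteness of local volumes, arXiv:2404.17134

[X-Z 3] Xu, C., Zhuang, Z.: Stable degeneration, non-degenerate forms, and Kaledin's conjecture (with an appendix by H. Guenancia), arXiv:2606.02401

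\end{document}
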